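\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem*{LI}{Length Inequality}
\DeclareMathOperator{\len}{len}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\ord}{ord}
\def\C{\mathbb C}\def\Z{\mathbb Z}\def\E{\mathbb E}
\def\cO{\mathcal O}\def\cR{\mathcal R}\def\cN{\mathcal N}
\def\cD{\mathcal D}\def\cV{\mathcal V}\def\cC{\mathcal C}\def\cK{\mathcal K}
\def\m{\mathfrak m}\def\cf{C_{n,r}}

\title[The corrected Durfee inequality]{The corrected Durfee inequality in dimension at most six and in codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Kerner and N\'emethi conjectured that $\cf\, p_g\le\mu$ for every isolated complete intersection singularity of dimension $n\ge3$ and codimension $r$, and proved it for homogeneous germs. We prove the conjecture, with no hypothesis on the germ, for $3\le n\le 6$ in every codimension and for $r=2$ in every dimension. For all $n\ge3$ we obtain $2^np_g<\mu$, where $2^n$ is the best constant independent of $r$. The main tool is a Minkowski-type `length inequality' in truncated symmetric algebras.
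\end{abstract}
\maketitle

\section{Introduction}

\subsection{}
Let $(X,0)\subset(\C^N,0)$ be a non-smooth isolated complete intersection singularity (ICIS) of dimension $n$ and codimension $r=N-n$, with Milnor number $\mu$ and geometric genus $p_g$. Durfee \cite{Du} asked whether $6p_g\le\mu$ when $n=2$. Kerner and N\'emethi \cite{KN1} showed that this bound, and its analogue $(n+1)!\,p_g\le\mu$, are false for $r\ge2$. They introduced the constants
\begin{equation}\label{eq:C}
\cf=\frac{r(r+1)\cdots(r+n-1)}{\E\,\Sigma^n},\qquad \Sigma=U_1+\dots+U_r,
\end{equation}
written here in terms of independent variables $U_i$, uniform on $[0,1]$. As $r$ grows, $\cf$ decreases from $(n+1)!$ to $2^n$. For cones over intersections of $r$ hypersurfaces of one large degree, $\mu/p_g$ tends to $\cf$.

\medskip\noindent
{\bf Conjecture} \cite{KN1}{\bf.} {\em Every ICIS of dimension $n\ge3$ satisfies $\cf\,p_g\le\mu$.}
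\medskip

The following cases are in the literature:

\cite{YZ} weighted homogeneous hypersurfaces;

\cite{KN1} homogeneous complete intersections;

\cite{KN2} Newton non-degenerate complete intersections whose diagrams are sufficiently large dilates of fixed ones;

\cite{LYZ} all hypersurfaces, in the strict form $(n+1)!\,p_g<\mu$.

\noindent For the related problem in dimension two see \cite{KoN,En}.

\subsection{}
We prove the following statements for an arbitrary ICIS of dimension $n\ge 3$.

\medskip\noindent
{\bf I.} {\em If $n\le6$, or if $r=2$, then $\cf\,p_g<\mu$.}

\noindent
{\bf II.} {\em For all $n$ and $r$ one has $\cf\,p_g\le\mu+\mu_1$, where $\mu_1$ is the Milnor number of a general hyperplane section.}

\noindent
{\bf III.} {\em For all $n$ and $r$ one has $2^np_g<\mu$.}
\medskip

The main result is {\bf I}. We add three remarks.

\noindent$\bullet$ By the examples above, the constant in {\bf I} is optimal for each pair $(n,r)$, and the constant in {\bf III} is optimal for each $n$.

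\noindent$\bullet$ We do not prove the full conjecture. For $n\ge7$ and $r\ge3$ we obtain only {\bf II} and {\bf III}.

\noindent$\bullet$ Reduction modulo $p$, the Cartier operator and logarithmic differential operators on the first blow-up are used for hypersurfaces in \cite{LYZ}. That paper also reports an argument of Du which counts Frobenius coefficients and brings in the genus of a hyperplane section. We use the same ingredients.

\subsection{}
Modulo a large prime $p$, the number $p^Np_g$ is the colength of a module stable under derivations. The symbols of its elements lie in a {\em truncated} symmetric algebra, whose monomials fill a cube. On the other hand, $\mu+\mu_1$ is a multiplicity in the full symmetric algebra. The Length Inequality of \S\ref{ss:LI} compares the two, and so takes over the role of the Combinatorial Inequality of \cite{KN1}. It gives {\bf II} at once.

The difficulty is to remove $\mu_1$. We construct additional symbols in low degrees, where the truncation has little effect. The Length Inequality then carries this saving to all higher degrees. This reduces {\bf I} to a numerical condition on $(n,r)$, which we check in \S\ref{ss:table}.

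\section{The $\mu$ and $p_g$ estimates}

\subsection{}
Let $(R,\m)$ be the algebraic local ring of $\C^N$ at $0$. By finite determinacy we may assume that $X$ is defined by an ideal $I=(f_1,\dots,f_r)\subset R$. Since $\cf$ decreases with $r$, we may also assume $I\subset\m^2$. As the case $r=1$ is settled in \cite{LYZ}, we assume $r\ge2$.

Choose general linear coordinates and put $x=x_1$. Let $X_i=X\cap\{x_1=\dots=x_i=0\}$, with local ring $\cO_i$ and Milnor number $\mu_i$. Put $S=\cO_i[\xi_1,\dots,\xi_r]$, graded by the degree in $\xi$. The Jacobian module $M\subset S^1$ is generated by the forms
\[\eta_a=\sum_b(\partial_af_b)\,\xi_b,\qquad 1\le a\le N,\]
and $\cR=\bigoplus M^l\subset S$ is its Rees algebra. We use the same letters on every $X_i$. When $X$ and $X_1$ occur together, a prime refers to $X_1$.

Let $d=n-i$ and $c_d=\binom{d+r-1}{d}$. For $d\ge1$ the module $M$ has analytic spread at most $d+r-1$ on $X_i$. By induction on $i$, the forms $\eta_{i+2},\dots,\eta_N$ therefore generate a reduction of it. By \cite{BR} and the L\^e--Greuel formula \cite{Lo}, its Buchsbaum--Rim multiplicity is $\mu_i+\mu_{i+1}$. Thus
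\begin{equation}\label{eq:BR}
\len(S^l/M^l)\sim\alpha_i\,\frac{l^d}{d!}\,\rk S^l,\qquad c_d\,\alpha_i=\mu_i+\mu_{i+1}.
\end{equation}
This also holds for $i=n$, with $\mu_{n+1}=1$. The number $\alpha_n$ is the multiplicity of $X$, so $\alpha_n\ge2^r$.

All fixed data are defined over a countable algebraically closed field $K\subset\C$. Write $K$ as an increasing union of finitely generated rings, and choose a geometric closed point of each. This gives a sequence of {\em reductions}, with characteristics $p\to\infty$. Any finite set of data over $K$ can eventually be reduced. The symbols $o(\cdot)$ refer to this sequence, and $c$ denotes constants independent of $p$ and of all degrees. By generic freeness, the lengths in \eqref{eq:BR} are eventually unchanged by reduction, for all $l$ simultaneously.

For $i\le n-2$ the ring $\cO_i$ is normal. The normalization $\overline\cR$ of $\cR$ is finite and agrees with $\cR$ off the origin. Hence
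\begin{equation}\label{eq:cond}
\m^c\,\overline\cR\subset\cR,
\end{equation}
both over $K$ and in the reductions.

\subsection{}\label{ss:LI}
Put $T_q=S/(\xi_1^q,\dots,\xi_r^q)$ and $T=T_p$. If $\rho$ is the density of $\Sigma$, then $\rk T^l=p^{r-1}(\rho(l/p)+o(1))$. For a submodule $G$ of finite colength in a free $\cO_i$-module $H$, put
\[\|G\|=\big(d!\,\len(H/G)/\rk H\big)^{1/d}.\]

\begin{LI}
Let $d\ge2$. Let $\cN\subset S$ be a graded $\cO_i$-subalgebra over $K$, with $\cN_1$ of finite colength. Then $\|\cN\|:=\lim\|\cN_l\|/l$ exists.

Consider a sequence of graded submodules $G\subset T_q$, with $q\to\infty$, either over $K$ or over the reductions. Assume that each element of $\cN$ eventually maps $G$ to itself. If $l/q\to u$ and $l'/q\to u'$, where $0<u<u'<r$, and $G_l\supset\m^{cq}T_q^l$, then
\begin{equation}\label{eq:LI}
\|G_{l'}\|\le\|G_l\|+(l'-l)\|\cN\|+o(q).
\end{equation}
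\end{LI}

The proof is in \S\ref{s:LI}. If $G_0\supset\m^c$, we may let $u\to0$ and obtain
\begin{equation}\label{eq:LI0}
\|G_l\|\le l\,\|\cN\|+o(q).
\end{equation}
Taking $q$ larger than the degrees involved gives the same statements in $S$. Note that $\|\cR\|=\alpha_i^{1/d}$.

Since the sequences are arbitrary, the errors are uniform when $u$, $u'-u$ and $r-u'$ stay away from zero. All norms below are $O(p)$, so the excluded degrees do not affect the limits of our sums.

\subsection{}
Define $\beta_0=1-2^{-r}$, $\beta_1=r-1$ and $\beta_d=c_d-c_{d-1}+\beta_{d-2}$. Write $y_+=\max(y,0)$.

\begin{Proposition}\label{p:mu}
Put $t_i=\alpha_{i+1}/\alpha_i$.

(1) On $X_i$, $i<n$, one has $\|M^l:x_{i+1}^a\|\ge\alpha_i^{1/d}(l-t_ia)_+-o(p)$ for $l,a=O(p)$.

(2) $t_0\le t_1\le\dots\le t_{n-1}\le1$.

(3) $\mu_i\ge\beta_{n-i}\,\alpha_i$.
\end{Proposition}

\begin{proof}
(1) The kernel and the cokernel of $x_{i+1}^a$ on $S^{l'}/M^{l'}$ have the same length. It is at most $a$ times the length of the cokernel of $x_{i+1}$. Hence
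\[\|M^{l'}:x_{i+1}^a\|^d\ge\alpha_i\big(l'^{\,d}-d\,t_ia\,l'^{\,d-1}\big)-o(p^d).\]
For $d=1$ this is the claim. For $d\ge2$ apply \eqref{eq:LI} to the $\cR$-module $\cR:x_{i+1}^a$, with $l'=\lambda p$, and then let $\lambda\to\infty$. The argument also works over $K$.

(2) Work over $K$ on $X_{i-1}$, where $1\le i\le n-1$. Finitely many height one primes of $\overline\cR$ contain $\m$, and at each of them the general form $x_i$ has the same order as $\m$. By \eqref{eq:cond}, $M^l:x_i^a\subset M^l:\m^{a+c}$. Now $\len(S^l/M^l)$ is the sum over $a\ge0$ of the colengths of the restrictions of $M^l:x_i^a$ to $X_i$. Estimating them by (1) gives $\alpha_{i-1}\ge\alpha_i/t_i$. Finally, $\alpha_{n-1}\ge\alpha_n$ because $M\subset\m S^1$.

(3) The cases $d=0,1$ follow from \eqref{eq:BR} and (2). For $d\ge2$, induction and (2) give
\[\mu_i=c_d\alpha_i-c_{d-1}\alpha_{i+1}+\mu_{i+2}\ge\alpha_i\,(c_d-c_{d-1}t_i+\beta_{d-2}t_i^2).\]
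The differences $c_e-c_{e-1}$, with $c_{-1}=0$, are non-decreasing, so $2\beta_{d-2}\le c_{d-1}$. Hence the last factor is smallest at $t_i=1$.
\end{proof}

\subsection{}
We pass to the reductions of $X$. Put $A=R/(f_1^p,\dots,f_r^p)$ and $F_l=I^{r(p-1)-l}A$. In multi-index notation, the assignment
\begin{equation}\label{eq:xi}
\xi^v\mapsto(-1)^{|v|}\,v!\,f^{\,p-1-v},\qquad 0\le v_b<p,
\end{equation}
identifies $T$ with $\gr^FA$. The derivation $\partial_a$ maps $F_l$ to $F_{l+1}$ and induces multiplication by $\eta_a$.

Let $\Tr:R\to R$ be the trace of Frobenius. Every $g\in R$ has the unique expansion
\begin{equation}\label{eq:exp}
g=\sum_{v\in[0,p)^N}\Tr(x^vg)^p\,x^{p-1-v},
\end{equation}
where $x^v$ is a monomial in all the coordinates.

Take a resolution $\pi:\tilde X\to X$ with $\m\cO_{\tilde X}=\cO(-Z)$. Trivializing $\omega_X$ by the Poincar\'e residue, regard $J_e=\pi_*\omega_{\tilde X}(-eZ)$, $e\in\Z$, as ideals of $\cO_0$. Then $\m J_e\subset J_{e+1}$ and $J_e:x=J_{e-1}$. Let $\ell(e)$ be the colength of $J_e$, so that $\ell(0)=p_g$. For $j\in\Z$ define
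\[B_j=\{g\in A:\ \Tr(x^vg)\in J_{\lfloor(|v|-j)/p\rfloor}\ \text{ for all } v\in\Z_{\ge0}^N\}.\]
These are $R$-submodules, and it suffices to test $v\in[0,p)^N$. They satisfy
\begin{equation}\label{eq:B}
\m B_j\subset B_{j-1},\quad B_j:x=B_{j+1},\quad \partial_aB_j\subset B_{j+1},\quad f^{p-1}\in B_c .
\end{equation}
The first two properties come from those of $J_e$. The third follows from the identity $\Tr(x^v\partial_ag)=-\Tr(g\,\partial_ax^v)$. For the last, note that $\Tr(f^{p-1}\cdot)$ induces the Cartier operator on $\omega_X$. This operator maps $J_e$ into $J_{\lfloor e/p\rfloor}$, and $1\in J_{-c}$.

In $A'=A/xA$ let $B'$ be generated by the $p$-th powers of the elements of $J_1$. It is stable under $\partial_2,\dots,\partial_N$, and by \eqref{eq:exp} it contains the image of $B_{-1}$. So $\gr B'\subset T'$ is stable under $\eta_2,\dots,\eta_N$, which generate a reduction of $M'$, and $\gr_0B'\supset\m^{c+1}$.

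\begin{Proposition}\label{p:pg}
For every non-decreasing sequence of integers $j(l)\ge0$,
\[p^Np_g\le\sum_l\len(T^l/\gr_lB_{j(l)})+\sum_l\Big(j(l)-\frac{(N-1)(p-1)}2\Big)\len(T'^{\,l}/\gr_lB').\]
\end{Proposition}

\begin{proof}
Write $E_l=\len(T'^{\,l}/\gr_lB')$. The ideal $J_e\cO_1$ has colength $\lambda(e)=\ell(e)-\ell(e-1)$, so $\sum E_l=p^{N-1}\lambda(1)$. Let $\bar B_j$ be the image of $B_j$ in $A'$. By \eqref{eq:exp},
\[\epsilon_j:=\len\big((B'+\bar B_j)/\bar B_j\big)=\sum_{w\in[0,p)^{N-1},\ |w|>j}\Big(\lambda\big(\lceil(|w|-j)/p\rceil\big)-\lambda(1)\Big).\]
Also $\len(A/B_0)=\sum_v\ell(\lfloor|v|/p\rfloor)$, and telescoping gives
\[\sum_{a=0}^{p-1}\ell\big(\lfloor(a+|w|)/p\rfloor\big)=p\,\ell(0)+\sum_{a=1}^{|w|}\lambda(\lceil a/p\rceil).\]
Summing over $w$, we get
\begin{equation}\label{eq:B0}
\len(A/B_0)=p^Np_g+\frac{(N-1)(p-1)}2\sum_lE_l+\sum_{j\ge0}\epsilon_j .
\end{equation}

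Now put $\tau(l,j)=\len A/(F_l+B_j)$. Then $\tau(l-1,j)-\tau(l,j)=\len(T^l/\gr_lB_j)$. The image of $B_{j+1}$ in $A/(F_l+B_j)$ is killed by $x$, and the kernel and cokernel of $x$ have equal length. Therefore
\[\tau(l,j)-\tau(l,j+1)\le\len A'/(F_l+\bar B_j)\le\epsilon_j+\sum_{l'>l}E_{l'}.\]
Add these relations along the staircase which starts at $(-1,0)$ and passes from $l-1$ to $l$ at height $j(l)$. The result is
\[\len(A/B_0)\le\sum_l\len(T^l/\gr_lB_{j(l)})+\sum_l j(l)E_l+\sum_{j\ge0}\epsilon_j.\]
Compare this with \eqref{eq:B0}.
\end{proof}

\section{The inequality $\cf\,p_g<\mu$}

In this section $t=\alpha_2/\alpha_1\in(0,1]$ and $u=l/p$. Define the {\em saving} $\delta(l,j)$ by
\[\|\gr_lB_j\|^n=p^n\big(\alpha_0u^n-n\,\alpha_1u^{n-1}\,\delta(l,j)\big).\]
By \eqref{eq:B}, $\bigoplus_l\gr_lB_{l+a}$ is an $\cR$-module, and for $a\ge0$ it contains $\m^c$. The function $(u^n-(u-y)^n)/u^{n-1}$ is non-decreasing in $u$ for $u\ge y\ge0$. So \eqref{eq:LI0} and \eqref{eq:LI} give
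\begin{equation}\label{eq:mono}
\delta(l,l+a)\ge-o(1),\qquad \delta(l',l'+a)\ge\delta(l,l+a)-o(1)\quad\text{for } l'>l .
\end{equation}

\subsection{}
We first obtain a saving in low degrees. Fix real numbers $0<L<J$ with $L<r$. Let $\theta(u)=(r-1)!\,\rho(u)/u^{r-1}$, the limit of $\rk T^l/\rk S^l$. For $0<u\le L$ put
\[\gamma_1=\frac un\Big(1-\big(2-\tfrac Ju\big)_+^n\Big),\qquad
\gamma_0=2\gamma_1-(J-u)\big(2-\tfrac Ju\big)_+^{n-1},\]
and $\gamma_t=t\gamma_1+(1-t)\gamma_0$. Then $\gamma_0\ge\gamma_1$, and
\begin{equation}\label{eq:tan}
\int_0^{J-u}(1-ty/u)_+^{n-1}\,dy\ge\gamma_t,
\end{equation}
because the left side is convex and decreasing in $t$, and $\gamma_t$ is its tangent at $t=1$.

\begin{Proposition}\label{p:low}
There are numbers $h_l$, with $-o(1)\le h_l\le J$, such that

(a) $\delta(l,\lfloor Jp\rfloor)\ge J-u-h_l/\theta(u)-o(1)$ for $0<u\le L$;

(b) $\sum_{l\le L'p}u^{N-2}h_l\le\sum_{l\le L'p}u^{N-2}(J-u-\gamma_t)+o(p)$ for every $L'\le L$.
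\end{Proposition}

\begin{proof}
We use an untruncated version of $A$, defined in any characteristic:
\[\cD=R[\xi]\Big/\sum_b\Big(f_b+\frac{\partial}{\partial\xi_b}\Big)R[\xi],\qquad \partial_a\ \text{ acting as }\ \partial_a+\eta_a.\]
Filter it by the submodules $\cD_l$ of $\xi$-degree at most $l$. Since the $f_b$ form a regular sequence, $\gr\cD=S$. In characteristic $p$, formula \eqref{eq:xi} defines a filtered map $\cD\to A$, the other monomials going to zero. It commutes with the $\partial_a$ and induces the projection $S\to T$.

\smallskip
{\bf Step 1.} Let $Y$ be the blow-up of the ambient space at $0$, with exceptional divisor $E$. In a standard chart, $E$ is given by one of the coordinates $z=x_a$. Let $\cV\subset\cD[1/z]$ be generated from $1$ by $\cO_Y$ and the logarithmic vector fields $x_a\partial_b$. We claim that $\gr\cV\subset S[1/z]$ is a finite module over $\bigoplus_l z^lM^l\cO_Y$.

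Over $\C$ and off $E$, the filtered module $\cD$ underlies the constant Hodge module of $X\setminus0$, up to a shift. Extend it to a pure Hodge module on $Y$ with strict support. Let $V$ be the step $V^{>-1}$ of its $V$-filtration along $E$. We use the following properties from \cite[\S3.2, \S5.1]{Sa1} and \cite{Sa2}:
\begin{itemize}
\item $V$ embeds in $V[1/z]=\cD[1/z]$ and is stable under logarithmic vector fields;
\item its Hodge pieces are the coherent sheaves $V\cap\cD_l[1/z]$;
\item the induced filtration on the nearby cycles $V/zV$ is good.
\end{itemize}
Thus finitely many homogeneous elements generate $\gr V$ both modulo $z$ and after inverting $z$. By Nakayama's lemma in each degree, they generate $\gr V$. Since $\cV\subset z^{-c}V$, the claim follows.

The claim has two consequences:
\begin{equation}\label{eq:V}
\gr_l\cV\subset z^{l-c}M^l\cO_Y,\qquad x/z\ \text{ is a non-zero-divisor on }\ S[1/z]/\gr\cV .
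\end{equation}
The first holds because $M=S^1$ off $E$. The second holds because $\gr\cV/z\gr\cV$ has finitely many associated primes and $x$ is general.

Both persist in the reductions, in all degrees. Indeed, in each chart choose finitely many elements of $\cV$, including $1$, whose symbols generate $\gr\cV$. The relations among these symbols, over the symmetric algebra of the logarithmic tangent sheaf, are finitely generated, and each generator lifts to a relation in $\cV$. By generic freeness they still generate all relations after reduction. Hence the chosen elements remain a standard basis, and $\gr\cV$ commutes with reduction. Generic freeness also preserves the injectivity of $x/z$ on $\gr\cV/z\gr\cV$.

\smallskip
{\bf Step 2.} Return to characteristic $p$. Let $W_j\subset\cD$ consist of the elements lying in $z^{-j}\cV$ in every chart. Then $1\in W_0$ and $\partial_aW_j\subset W_{j+1}$. By \eqref{eq:V}, $W_j:x=W_{j+1}$.

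If $w\in W_j$, then for large $e$ the element $x^{e+j}w$ is a combination, with coefficients in $\m^e$, of words in the $x_a\partial_b$ applied to $1$. By \eqref{eq:B}, $W_j$ therefore maps into $B_{j+c}$.

Let $\bar W_j$ be the image of $W_j$ in $\cD/x\cD$. For $l\le j$ we have
\begin{equation}\label{eq:W}
M^l\subset\gr_lW_j\subset M^l:\m^{j-l+c},\qquad \gr_l\bar W_j\subset M'^{\,l}:\m^{j-l+c}.
\end{equation}
The upper bound on $\gr_lW_j$ follows from \eqref{eq:V} and \eqref{eq:cond}, since a global section of $M^l\cO_Y$ is integral over $\cR$. By the second part of \eqref{eq:V}, the symbols of $\cV$ modulo $x/z$ are restrictions of symbols of $\cV$. So the same argument applies on $X_1$.

Put $\kappa(l,j)=\len\cD_l/(\cD_l\cap W_j)$. Comparing the kernel and the cokernel of $x$, we get for $l\le j$
\[\kappa(l,j)-\kappa(l,j+1)\ge\sum_{l'\le l}\len\big(S'^{\,l'}/(M'^{\,l'}:x_2^{\,j-l'+c})\big).\]
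Write $Q_l=\len(S^l/M^l)$ and $Q_l'=\len(S'^{\,l}/M'^{\,l})$. Then $\kappa(l,l)\le\kappa(l-1,l)+Q_l$. Follow the diagonal up to $l_0\le j$, and then raise the second argument to $j$. This gives
\begin{equation}\label{eq:kappa}
\kappa(l_0,j)\le\sum_{l\le l_0}\Big(Q_l-\sum_{0\le a<j-l}\len\big(S'^{\,l}/(M'^{\,l}:x_2^{\,a+c})\big)\Big).
\end{equation}
Take $j=\lfloor Jp\rfloor-c$ and define $h_l$ by
\[\len(S^l/\gr_lW_j)=Q_l-p\,(J-u-h_l)\,Q_l'.\]
The bounds on $h_l$ follow from \eqref{eq:W}. Part (b) follows from \eqref{eq:kappa}, Proposition \ref{p:mu}(1) and \eqref{eq:tan}.

\smallskip
{\bf Step 3.} We show that for $a=O(p)$ the module $G=M^l:x^a$ satisfies
\begin{equation}\label{eq:colon}
\len(T^l/G)\le\theta(u)\len(S^l/G)+o(p^{N-1}).
\end{equation}
Let $H_{l,e}\subset S'^{\,l}$ be the restriction of $M^l:x^e$ to $X_1$. Then
\[\len(T^l/G)\le\sum_{e\ge a}\len(T'^{\,l}/H_{l,e}),\qquad \len(S^l/G)=Q_l-\sum_{e<a}\len(S'^{\,l}/H_{l,e}).\]
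For $y\ge0$ consider over $K$ the algebra $\cN^y=\bigoplus_lH_{l,\lfloor yl\rfloor}$, and put $\psi(y)=\|\cN^y\|^{n-1}/(n-1)!$. This function is non-increasing, has bounded support, and $\int_0^\infty\psi=\alpha_0/n!$ by \eqref{eq:BR}.

Each element of $\cN^y$ eventually reduces into the corresponding algebra in characteristic $p$. So \eqref{eq:LI0} applies in both $T'$ and $S'$. Up to $o(p^{N-1})$, it bounds the two sums above by
\[l^n\rk T^l\int_{a/l}^\infty\psi\qquad\text{and}\qquad l^n\rk S^l\int_0^{a/l}\psi.\]
This proves \eqref{eq:colon}.

Finally take $a=j-l+c$, so that $G\supset\gr_lW_j$. Up to $o(p^{N-1})$,
\begin{align*}
\len(T^l/\gr_lB_{\lfloor Jp\rfloor})&\le\len(T^l/G)+\len(G/\gr_lW_j)\\
&\le\len(S^l/\gr_lW_j)-(1-\theta)\len(S^l/G)\\
&\le\theta\,\big(Q_l-p(J-u)Q_l'\big)+p\,h_lQ_l'.
\end{align*}
The last line uses $\len(S^l/G)\ge Q_l-aQ'_l$. This is (a).
\end{proof}

\subsection{}
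To treat several codimensions at once, fix an integer $r_0$ with $2\le r_0\le r$. Put
\[\theta_0(u)=1-r_0(1-1/u)_+^{r_0-1},\]
and assume $\theta_0(L)>0$. The number $\theta(u)$ is the probability that $r-1$ random points cut $[0,u]$ into pieces of length at most $1$. It increases with $r$, so $\theta\ge\theta_0$. We call the case $r=r_0$, $L\le2$ {\em exact}; then $\theta=\theta_0$ on $[0,L]$. Define
\begin{gather*}
\langle\varphi\rangle=\frac{\int_0^L u^{n+r_0-2}\varphi\,du}{\int_0^Lu^{n+r_0-2}\theta_0\,du},\qquad
k=\langle(J-u)\theta_0\rangle,\qquad \sigma_t=k-\langle J-u-\gamma_t\rangle,\\
s=\frac{N-1}2,\qquad
\Lambda=\sup_{y\ge0}\frac{\E\big[(\Sigma+k-s)(\Sigma-y)_+^{n-1}\big]}{\E\,\Sigma^{n-1}},\\
g=\frac{\E\,\Sigma^n}{(N-1)\,\E\,\Sigma^{n-1}},\qquad b=\frac{\beta_{n-2}}{c_{n-1}}.
\end{gather*}
Put $\varpi=0$ in the exact case. Otherwise put
\[\varpi=\frac{\E[\Sigma^{n-1};\,\Sigma\le L]}{\E\,\Sigma^{n-1}}\le\frac{L^{N-1}}{(N-1)\,(r-1)!\ \E\,\Sigma^{n-1}}.\]
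Apart from $t$, none of these data depends on the germ.

\begin{Theorem}\label{t:crit}
For all such $r_0$, $L$ and $J$,
\[\mu-\cf\,p_g\ \ge\ \frac{\mu_1+\mu_2}{g}\,\Big((1-\varpi)\sigma_t-\Lambda-g(1-bt)\Big).\]
\end{Theorem}

\begin{proof}
Choose a random degree $l_0\le Lp$, with weight proportional to $u^{n+r_0-2}\theta_0(u)$. Since $u^{r_0-r}$ is non-increasing, summation by parts shows that Proposition \ref{p:low}(b) remains true with the weight $u^{n+r_0-2}$. Together with (a) and $\theta\ge\theta_0$, this shows that the mean of $\delta(l_0,\lfloor Jp\rfloor)$ is at least $\sigma_t-o(1)$.

Apply Proposition \ref{p:pg} with $j(l)=\lfloor Jp\rfloor+l-l_0$. In the exact case, modify this by putting $j(l)=\lfloor Jp\rfloor$ for $l\le Lp$. Take the mean over $l_0$ and divide by $p^N$.

By \eqref{eq:mono}, each degree $l>Lp$ has mean saving at least $\sigma_t-o(1)$, and each degree $l\le Lp$ has saving at least $-o(1)$. In the exact case the weight of $l_0$ is proportional to $\rho(u)u^{n-1}$, so the degrees $l\le Lp$ also save $\sigma_t$ on average. Hence the first sum in Proposition \ref{p:pg} contributes at most
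\[\frac{\alpha_0\,\E\,\Sigma^n}{n!}-\frac{\alpha_1\,\E\,\Sigma^{n-1}}{(n-1)!}\,(1-\varpi)\sigma_t+o(1).\]

For the second sum write $\|\gr_lB'\|=p\,\alpha_1^{1/(n-1)}e(u)$. By \eqref{eq:LI} and \eqref{eq:LI0}, $u-e(u)$ is non-negative and non-decreasing, up to $o(1)$. Let $\bar J(u)$ be the limit of the mean of $j(l)/p$; it is non-decreasing. If $\bar J\le s$ throughout, the contribution is at most $o(1)$.

Otherwise let $y$ be the value of $u-e(u)$ at the point where $\bar J-s$ becomes positive. Up to $o(1)$, we have $e(u)\ge(u-y)_+$ before this point and $e(u)\le(u-y)_+$ after it. So the contribution is at most
\[\frac{\alpha_1}{(n-1)!}\,\E\big[(\bar J(\Sigma)-s)(\Sigma-y)_+^{n-1}\big]+o(1).\]
Here $\bar J(u)=u+k$, except on $[0,L]$ in the exact case. There $\bar J-u-k$ is decreasing and has mean zero for the weight $\rho u^{n-1}$, while $(1-y/u)_+^{n-1}$ is non-decreasing. By Chebyshev's inequality we may replace $\bar J$ by $u+k$. In all cases we obtain
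\[p_g\le\frac{\alpha_0\,\E\,\Sigma^n}{n!}-\frac{\alpha_1\,\E\,\Sigma^{n-1}}{(n-1)!}\big((1-\varpi)\sigma_t-\Lambda\big).\]
By \eqref{eq:C} and \eqref{eq:BR}, this reads
\[\cf\,p_g\le\mu+\mu_1-\frac{\mu_1+\mu_2}g\big((1-\varpi)\sigma_t-\Lambda\big).\]
Proposition \ref{p:mu}(3) gives $\mu_2\ge bt(\mu_1+\mu_2)$, that is, $\mu_1\le(1-bt)(\mu_1+\mu_2)$.
\end{proof}

\begin{Lemma}\label{l:stein}
For $e\ge0$ one has $\E\,\Sigma^{e+1}\le(\frac r2+\frac e6)\,\E\,\Sigma^e$; in particular $g<\frac12$. If $2k<n-1$, then
\[\Lambda\le\frac16\Big(\frac{n-2}{3(n-1-2k)}\Big)^{n-2}.\]
\end{Lemma}

\begin{proof}
Put $\tau=\frac12\sum U_i(1-U_i)$. Integration by parts gives
\[\E[(\Sigma-r/2)\varphi(\Sigma)]=\E[\tau\varphi'(\Sigma)].\]
Since $3^e\le\binom{2e+1}e$, each moment of $3U_i(1-U_i)$ is at most that of $U_i$. Hence $\E\tau^e\le6^{-e}\,\E\Sigma^e$, and H\"older's inequality gives the first assertion.

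With $w=(\Sigma-y)_+$, the numerator of $\Lambda$ equals
\[\E\big[(n-1)\tau w^{n-2}-(\tfrac{n-1}2-k)w^{n-1}\big].\]
Maximize the integrand over $w\ge0$ and use the bound on $\E\tau^{n-1}$.
\end{proof}

\subsection{}\label{ss:table}
{\em Proof of {\bf I}.} The bracket in Theorem \ref{t:crit} is affine in $t$. So it suffices to choose parameters which make it positive at $t=1$ and at $t=0$.

First let $r=2$ and $n\ge6$. Take $r_0=2$, $L=1$, $J=2$. Then $k=\frac{n+3}{n+2}$, so $\Sigma+k\le s$ and $\Lambda=0$. Also $\sigma_1=\frac{n+1}{n(n+2)}$ and $\sigma_0=2\sigma_1$. From $\E\Sigma^e=\frac{2^{e+2}-2}{(e+1)(e+2)}$ we get $g<\frac2{n+2}$. From $\beta_d\ge\frac{d+1}2$ we get $b\ge\frac{n-1}{2n}$. Hence $g(1-b)<\sigma_1$ and $g<\sigma_0$.

The remaining cases are listed below. In each row $r_0$ is the smallest $r$ of the row, and the entries are valid for all $r$ in the row. The column $\sigma$ is a lower bound for $(1-\varpi)\sigma_1$. The columns $k$, $\Lambda$ and $g^*$ are upper bounds for $k$, $\Lambda$ and $g(1-b)$.

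\begin{center}\footnotesize\setlength{\tabcolsep}{3pt}
\begin{tabular}{ccccccc|ccccccc}
$r$&$L$&$J$&$k$&$\sigma$&$\Lambda$&$g^*$&$r$&$L$&$J$&$k$&$\sigma$&$\Lambda$&$g^*$\\\hline
\multicolumn{7}{c|}{$n=3$}&\multicolumn{7}{c}{$n=5$}\\
2&1&1.4&.600&.246&.018$^\dagger$&.215& 2&1&1.5&.643&.169&.009&.146\\
3&1.3&1.7&.626&.297&.035$^\dagger$&.240& 3&1.2&1.7&.654&.195&.009&.172\\
4&1.5&1.9&.623&.330&.042$^\dagger$&.270& 4&1.4&2&.760&.224&.011&.200\\
5&1.75&2.15&.630&.362&.049$^\dagger$&.295& 5&1.6&2.2&.765&.253&.012&.224\\
6&2&2.4&.634&.389&.054$^\dagger$&.316& 6--7&1.8&2.5&.869&.283&.015&.262\\
7--8&2.2&2.65&.682&.421&.072$^\dagger$&.348& 8--11&2.2&3&.975&.341&.020&.317\\
9--10&2.6&3.05&.678&.459&.087&.371& 12--19&3&3.9&1.083&.446&.028&.373\\
11--14&3&3.5&.725&.509&.102&.402& $\ge20$&4&5&1.163&.598&.036&.500\\
15--24&3.8&4.3&.721&.548&.100&.438& \multicolumn{7}{c}{$n=6$}\\
$\ge25$&5.4&6&.800&.654&.139&.500& 3&1.2&1.7&.637&.163&.003&.151\\
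\multicolumn{7}{c|}{$n=4$}& 4&1.4&2&.744&.185&.004&.179\\
2&1&1.4&.567&.199&.022&.156& 5&1.6&2.2&.750&.210&.004&.202\\
3&1.25&1.7&.634&.238&.025&.196& 6&1.8&2.5&.855&.233&.005&.221\\
4&1.5&2&.696&.276&.029&.227& 7&2&2.75&.909&.257&.006&.239\\
5--6&1.7&2.25&.747&.311&.033&.275& 8--9&2.2&3&.962&.281&.006&.273\\
7--9&2&2.6&.788&.371&.037&.324& 10--13&2.6&3.5&1.068&.327&.008&.313\\
10--19&2.6&3.3&.892&.462&.051&.396& 14--19&3.2&4.2&1.164&.416&.011&.352\\
$\ge20$&4&4.8&.970&.629&.066&.500& $\ge20$&4&5.2&1.357&.536&.020&.500
\end{tabular}
\end{center}

The numbers $k$ and $\sigma_t$ are quotients of integrals of explicit piecewise polynomials. The stated bound for $\varpi$ decreases with $r$ within each row. The bound for $\Lambda$ is that of Lemma \ref{l:stein}, except in the rows marked $\dagger$. There, for each $r\le8$, one maximizes the defining piecewise polynomial in $y$ directly, using
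\[\E(\Sigma-y)_+^e=\frac{e!}{(e+r)!}\sum_{i=0}^r(-1)^i\binom ri(r-i-y)_+^{e+r}.\]

Every row has $\sigma>\Lambda+g^*$, which settles $t=1$. In the rows with bounded $r$, the same evaluation gives $(1-\varpi)(\sigma_0-\sigma_1)>0.14$ and $gb<0.13$, which settles $t=0$. In the four unbounded rows, the case $t=0$ follows from $\sigma_0\ge\sigma_1$ and $g<\frac12$. \qed

\section{Proof of the Length Inequality}\label{s:LI}

Let $\Pi_u=\{v\in[0,1]^r:\sum v_i=u\}$, and let $D$ be uniformly distributed on the standard simplex $\Pi_1$. We write $V\preceq D$ if $\E\varphi(V)\le\E\varphi(D)$ for every convex function $\varphi$.

\begin{Lemma}\label{l:couple}
For $0<u<u'<r$ there are jointly distributed points $P$ and $P'$, uniform on $\Pi_u$ and $\Pi_{u'}$ respectively, such that $(P'-P)/(u'-u)\preceq D$.
\end{Lemma}

\begin{proof}
We use induction on $r$, the case $r=1$ being trivial. Let $\phi$ be the density of the first coordinate on $\Pi_u$, and let $z_u(w)$, $0<w<1$, be its quantile function. We claim that $V=\partial z_u/\partial u$ satisfies $0\le V\le1$ and $V\preceq D_1$ when $w$ is uniform.

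For $r=2$, $V$ equals $w$ or $1-w$. Let $r\ge3$. Then $\phi(z)=\rho_{r-1}(u-z)/\rho_r(u)$, where the index is the number of summands. Differentiating $\int_0^{z_u}\phi=w$ gives
\[V=1-h(w)/H(w),\qquad H(w)=\phi(z_u(w)),\qquad h(w)=(1-w)H(0)+wH(1).\]
By the Brunn--Minkowski theorem, $\phi^{1/(r-2)}$ is concave on its support. Equivalently, $H^\kappa$ is concave for $\kappa=\frac{r-1}{r-2}$. In particular $H\ge h$, so $0\le V\le1$. Also $\E V=1/r$, because $\E z_u=u/r$.

Consider the set
\[\{(Y,y):\ Y\ge1,\ 0\le y\le Y,\ \ Y\,H(y/Y)^\kappa\ge(Y\,h(y/Y))^\kappa\}.\]
It is convex, since the left side of the last inequality is concave and the right side is convex. Its section at $Y=(1-a)^{1-r}$ has length $\mathbb P(V\ge a)/\mathbb P(D_1\ge a)$. This length is $1$ at $Y=1$ and is concave in $Y$ as long as the section is non-empty. So $\mathbb P(V\ge a)-\mathbb P(D_1\ge a)$ changes sign at most once, from plus to minus. The means being equal, $V\preceq D_1$.

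Now take $P_1=z_u(w)$ and $P'_1=z_{u'}(w)$. By Jensen's inequality, $(P_1'-P_1)/(u'-u)\preceq D_1$. Given $w$, couple the other coordinates by induction; their sums satisfy $u-P_1\le u'-P_1'$. If $\hat D$ is uniform on the simplex in $r-1$ coordinates, then $a\mapsto\E\varphi(a,(1-a)\hat D)$ is convex for convex $\varphi$. The lemma follows.
\end{proof}

We now prove \eqref{eq:LI}. We use valuations and convex cones as in \cite{KK}. The sets attached to $G$ need not be convex, so we add radial functions, as in the complemented Brunn--Minkowski inequality of \cite{MR}.

\smallskip
{\bf Step 1.} Write $\cO=\cO_i$. Choose a point over $0$ on a resolution of $X_i$, and local coordinates there. Let $\nu(g)\in\Z_{\ge0}^d$ be the smallest exponent of $g$ in the degree-lexicographic order. The values of $\nu$ on $\cO$ generate $\Z^d$; let $\cC$ be their closed convex cone over $K$. By Izumi's theorem, $\ord_\m g\le|\nu(g)|\le c\ord_\m g$. We use two standard facts, see \cite{KK}.
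\begin{enumerate}
\item[(i)] Let a semigroup generate a lattice, and let $\Omega_0$ be a compact subset of the interior of its cone. Then some finitely generated subsemigroup contains all lattice points of $q\Omega_0$ for all large $q$.
\item[(ii)] The Samuel multiplicities of the ideals $\mathfrak q_a=\{|\nu|\ge a\}$ satisfy
\[e(\mathfrak q_a)/(d!\,a^d)\to\vol\{z\in\cC:|z|<1\}.\]
\end{enumerate}
The same coordinates define $\nu$ on the reductions, and each fixed element eventually keeps its value.

Let $\mathfrak g\supset\m^{cq}$ be any sequence of ideals. For a large fixed $c'$ we claim that
\begin{equation}\label{eq:count}
\len(\cO/\mathfrak g)=\#\{z\in\cC\cap\Z^d:\ |z|<c'q,\ z\notin\nu(\mathfrak g)\}+o(q^d).
\end{equation}
By (i), all but $o(q^d)$ lattice points of the region $\{z\in\cC:|z|<c'q\}$ are values of $\nu$. Fix $a$, and let $\mathfrak b$ be the reduction of $\mathfrak q_a^{\lceil c'q/a\rceil}$. By Izumi's theorem $\mathfrak b\subset\mathfrak g$. The values in the region which lie outside $\nu(\mathfrak g)$ number at most $\len(\cO/\mathfrak g)$. Those inside $\nu(\mathfrak g)$ number at most $\len(\mathfrak g/\mathfrak b)$. By generic freeness and (ii), the sum of these two lengths exceeds the volume of the region by at most $\varepsilon q^d$, where $\varepsilon\to0$ as $a\to\infty$. This proves \eqref{eq:count}.

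\smallskip
{\bf Step 2.} For a homogeneous element of $S$ or $T_q$ with lexicographically leading term $g\,\xi^v$, take $(v,\nu(g))$ as its value. Values add under multiplication as long as the $\xi$-exponent stays in $[0,q)^r$. The colength of a submodule is the sum of the colengths of its ideals of leading coefficients. So \eqref{eq:count} computes it by counting missing values.

Let $\cK$ be the closed convex cone of the values of $\cN$; these values generate $\Z^{r+d}$. After passing to a subsequence, the sets $q^{-1}\nu(G_l)\cap([0,1]^r\times\cC)$ converge in the Kuratowski sense to a closed set $\Omega\subset\Pi_u\times\cC$. It is stable under adding $0\times\cC$. For $\omega$ in the interior of $\cC$ with $|\omega|=1$, define
\[\varrho(v,\omega)=\inf\{y:(v,y\omega)\in\Omega\},\qquad a(v,\omega)=\inf\{y:(v,y\omega)\in\cK\}.\]
By (i) and Izumi's theorem, both functions are bounded for bounded $v$. The function $a$ is convex and positively homogeneous in $v$.

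Normalize $d\omega$ so that a star-shaped set with radial function $\varphi$ has volume $\frac1{d!}\int\varphi^d\,d\omega$. By (i), the limit $\|\cN\|$ exists and
\[\|\cN\|^d=\E\int a(D,\omega)^d\,d\omega.\]
A point outside $\Omega$ has a neighbourhood which eventually contains no rescaled value of $G_l$. Hence, with $P$ and $P'$ as in Lemma \ref{l:couple},
\[\liminf\,(\|G_l\|/q)^d\ge\E\int\varrho(P,\omega)^d\,d\omega.\]

Next take a point of $\Omega+\operatorname{int}\cK$ lying over the relative interior of $\Pi_{u'}$. By (i), all rescaled lattice points of degree $l'$ near it are eventually values of $G_{l'}$. Lemma \ref{l:couple} implies that $P'-P$ has positive coordinates almost surely. Therefore
\[\limsup\,(\|G_{l'}\|/q)^d\le\E\int\big(\varrho(P,\omega)+a(P'-P,\omega)\big)^d\,d\omega.\]
As $a^d$ is convex in $v$, the same lemma gives
\[\E\int a(P'-P,\omega)^d\,d\omega\le(u'-u)^d\,\|\cN\|^d.\]
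Minkowski's inequality in $L^d$ now yields \eqref{eq:LI}. \qed

\section{Arbitrary dimension and codimension}

{\em Proof of {\bf II}.} Let $B\subset A$ be generated by the $p$-th powers of the elements of $J_0$. It has colength $p^Np_g$, is stable under all the $\partial_a$, and contains $B_0\supset\m^cf^{p-1}$. By \eqref{eq:LI0}, $\|\gr_lB\|\le l\,\alpha_0^{1/n}+o(p)$. Summing over $l$ gives
\[p_g\le\frac{\alpha_0\,\E\,\Sigma^n}{n!}=\frac{\mu+\mu_1}{\cf}.\qquad\qed\]

{\em Proof of {\bf III}.} Since $\cf>2^n$, by {\bf I} we may assume $n\ge7$ and $r\ge3$. Proposition \ref{p:mu}(2) and {\bf II} give
\[\mu=c_n\alpha_0-c_{n-1}\alpha_1+\mu_2>\frac{r-1}{N-1}\,(\mu+\mu_1)\ge\frac{r-1}{N-1}\,\cf\,p_g .\]
It remains to see that $2^{-n}\cf\ge1+\frac n{r-1}$. By Lemma \ref{l:stein},
\[2^{-n}\cf\ge\prod_{e=0}^{n-1}\Big(1+\frac{2e}{3r+e}\Big)\ge1+\frac{n(n-1)}{3r+n-1}.\]
For $r\ge4$ this suffices, because $(n-1)(r-2)\ge3r$. For $r=3$ the product is at least $(3/2)^{n-3}\ge1+n/2$. \qed

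\medskip
Theorem \ref{t:crit} holds in every dimension, but the saving it provides is at most $\sigma_1\le L/n$, while $L$ is limited by the truncation. Already for $(n,r)=(7,4)$ we have not found parameters for which it implies the conjecture.

\end{document}
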